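\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbf R}}
\newcommand{\QQ}{{\mathbf Q}}
\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\Sol}{{\mathrm{Sol}}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\tr}{{\mathrm{tr}}}
\newcommand{\Ends}{{\mathrm{End}}}
\newcommand{\uA}{{\mathsf A}}
\newcommand{\uB}{{\mathsf B}}
\newcommand{\Heis}{{\mathsf H}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\tree}{{\mathcal T}}
\newcommand{\hyp}{{\mathcal H}}
\newcommand{\Sal}{{\widetilde{\mathcal S}}}

\title[Universal virtual embeddings]{Universal virtual embeddings of graph manifold groups}
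\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57M05; Secondary 20F65, 20H20}

\begin{document}

\begin{abstract}
We exhibit a single right-angled Artin group, of dimension four, into which the fundamental group of every nonpositively curved graph manifold virtually embeds, and we show that dimension three does not suffice. We also exhibit a single graph product of Heisenberg groups and cyclic groups which plays this role for all graph manifolds except the $\Sol$-manifolds. It follows that every compact $3$-manifold group is linear over the integers and virtually bi-orderable.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about embedding finite-index subgroups of graph manifold groups into groups that do not depend on the manifold. Let $\uA$ be the right-angled Artin group with the eighteen generators $x_{ik},t_{ik}$, where $1\le i,k\le3$, and the relations
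$$[x_{ik},x_{jl}]=1\ \text{ if } i\ne j,\qquad [t_{ik},x_{jl}]=1\ \text{ if }(i,k)\ne(j,l).$$
Its Salvetti complex has dimension four. With the terminology of Section \ref{Sec-Prelim}, our first theorem reads:

\begin{theorem}\label{main-A}
For an aspherical compact graph manifold $M$, the following are equivalent:
\begin{enumerate}
\item $M$ is nonpositively curved;
\item $M$ is virtually homotopy equivalent to a special cube complex of dimension at most four;
\item $\pi_1(M)$ virtually embeds into $\uA$.
\end{enumerate}
The equivalence fails if four is replaced by three in (2).
\end{theorem}

Yi Liu proved the equivalence with a cube complex and a right-angled Artin group that depend on $M$ \cite[Theorem 1.1]{Liu}. The bounded case was obtained independently by Piotr Przytycki and Daniel Wise \cite{PW1}. The dimension of Liu's complex is bounded in terms of the number of JSJ pieces of a finite cover \cite[Proposition 4.1]{Liu}. Theorem \ref{main-A} gives the optimal absolute bound. One cannot ask in addition for a compact complex, by work of Mark Hagen and Przytycki \cite{HP}.

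Our second theorem removes the curvature assumption. Let $\Heis$ be the integral Heisenberg group, and let $\Heis_1,\dots,\Heis_4$ be copies of it. Let $\uB$ be obtained from
$$(\Heis_1*\langle u_1\rangle)\times\cdots\times(\Heis_4*\langle u_4\rangle)$$
by adjoining generators $t_1,\dots,t_4$, where $t_j$ commutes with every $\Heis_l$, and with $u_l$ for $l\ne j$. Thus $\uB$ is a graph product of four copies of $\Heis$ and eight copies of $\ZZ$.

\begin{theorem}\label{main-B}
For an aspherical compact graph manifold $M$, the following are equivalent:
\begin{enumerate}
\item $M$ is not a $\Sol$-manifold;
\item $\pi_1(M)$ virtually embeds into $\uB$;
\item $\pi_1(M)$ is virtually residually torsion-free nilpotent.
\end{enumerate}
\end{theorem}

We also prove that linearity over $\ZZ$ is preserved by finite graph products (Proposition \ref{integral}). Together with the theorems of Ian Agol \cite{Ag} and of Przytycki and Wise \cite{PW2}, this yields:

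\begin{cor}\label{main-cor}
The fundamental group of any compact graph manifold virtually embeds into $\SL(48,\ZZ)$. The fundamental group of any compact $3$-manifold embeds into $\SL(n,\ZZ)$ for some $n$, and is virtually bi-orderable.
\end{cor}

After \cite{Liu,Ag,PW2}, the linearity of $3$-manifold groups remained open only for closed graph manifolds with no nonpositively curved metric. That case was settled very recently by Wise \cite{Wi}, and independently by Xiaolei Wu and Shengkui Ye \cite{WY}. Wise virtually embeds the group of a closed nongeometric graph manifold into $\GL(5,\QQ[u])$, and remarks that one can also obtain an embedding into $\SL(n,\ZZ[u])$. Wu and Ye virtually embed it into $\GL(73,\RR)$. Both arguments detect nontrivial elements by a leading coefficient in transcendental parameters, and do not provide integral or discrete representations. Corollary \ref{main-cor} provides them. The question of virtual bi-orderability was raised by Steven Boyer, Dale Rolfsen and Bert Wiest \cite{BRW}. To our knowledge it too was open for these graph manifolds.

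The two theorems are proved together. In a finite cover, we color the JSJ pieces with a fixed number of colors, and find for each color a homomorphism that kills exactly the fibers of that color. Two colors suffice for homomorphisms to $\Heis$, because a handle of the base surface can absorb any central error. This use of the Heisenberg group also appears in \cite{Wi}. For homomorphisms to $\ZZ$, we show that three colors suffice when $M$ is nonpositively curved. Next we fold each piece onto a planar surface. This turns each of our homomorphisms into one that tells apart the boundary planes of a half of a piece. Finally we adjoin stable letters that record the crossings of these planes. The homomorphisms to $\ZZ$ and the stable letters are counterparts of the classes $\xi^j$ and of the cut-type hyperplanes in \cite[Section 4]{Liu}.

Section \ref{Sec-Prelim} fixes notation. The colorings are constructed in Section \ref{Sec-Color}, and the embeddings in Section \ref{Sec-Embed}. Section \ref{Sec-Three} rules out dimension three, and Section \ref{Sec-Integral} treats integral representations. The results stated above are deduced in Section \ref{Sec-Proof}.

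\section{Preliminaries}\label{Sec-Prelim}

\subsection{Graph manifolds}\label{Subsec-GM}
As in \cite{Liu}, a \emph{graph manifold} is a compact, connected, orientable, irreducible $3$-manifold whose JSJ pieces are all Seifert fibered. This includes Seifert fibered spaces and \emph{$\Sol$-manifolds}, that is, manifolds finitely covered by a torus bundle with Anosov monodromy. A compact $3$-manifold is \emph{nonpositively curved} if its interior has a complete metric of nonpositive sectional curvature.

We call a closed oriented graph manifold $M$ \emph{standard} if its JSJ pieces are oriented products $J_v=F_v\times S^1$, where $F_v$ is an oriented surface of positive genus with nonempty boundary. Finite covers of standard manifolds are standard. Every closed graph manifold that is neither Seifert fibered nor a $\Sol$-manifold has a standard finite cover \cite[Lemma 2.1]{KL}.

Let $M$ be standard, with JSJ graph $\Lambda$. An end $\delta$ of an edge $e(\delta)$ is attached to a vertex $v(\delta)$, and $\bar\delta$ denotes the opposite end. We write $\Ends(v)$ for the set of ends at $v$, and $f_v$ for the oriented fiber of $J_v$. The torus $T_\delta\subset\partial J_{v(\delta)}$ carries a fiber $f_\delta$ and an oriented boundary curve $c_\delta$ of $F_{v(\delta)}$. In $H_1(T_\delta)$ we have
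$$[f_{\bar\delta}]=p_\delta[f_\delta]+b_\delta[c_\delta]$$
for integers $p_\delta$ and $b_\delta\neq0$. The gluing reverses orientation, so $b_\delta=b_{\bar\delta}$. The \emph{charge} of $v$ is $k_v=\sum_{\delta\in\Ends(v)}p_\delta/b_\delta$. Since $\partial F_v$ is null-homologous,
\begin{equation}\label{charge}
\sum_{\delta\in\Ends(v)}\frac{[f_{\bar\delta}]}{b_\delta}=k_v[f_v]\quad\text{in }H_1(J_v;\QQ).
\end{equation}

In the Bass--Serre tree, the stabilizers of two distinct edges at a vertex intersect in the fiber subgroup, which is the center of the vertex stabilizer. Fiber subgroups of adjacent vertices intersect trivially. Hence $\pi_1(M)$ acts faithfully on this tree. Moreover, an edge stabilizer fixes only one edge, so it is its own centralizer.

Suppose that homomorphisms from the groups $\pi_1(J_v)$ to a group $K$ are given, and that on each JSJ torus the two restrictions are conjugate. By the presentation of a graph of groups, there is a homomorphism $\pi_1(M)\to K$ that restricts to a conjugate of each of them. We say it is obtained by \emph{gluing}.

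\subsection{Right-angled Artin groups}\label{Subsec-RAAG}
The \emph{graph product} of groups indexed by the vertices of a simplicial graph $\Gamma$ is their free product, modulo the relations that adjacent vertex groups commute. If all the vertex groups are $\ZZ$, this is the right-angled Artin group $A(\Gamma)$. It acts freely on the universal cover $\Sal(\Gamma)$ of its Salvetti complex. Special cube complexes are always assumed to be nonpositively curved. They are the cube complexes admitting a local isometry to a Salvetti complex \cite[Theorem 4.2]{HW}.

Section \ref{Sec-Three} uses the Centralizer Theorem of \cite{Serv}. A cyclically reduced element $g\ne1$ of $A(\Gamma)$ can be written as $h_1^{n_1}\cdots h_m^{n_m}$, where no $h_i$ is a proper power, and the supports of the $h_i$ are the indecomposable join factors of the support of $g$. The centralizer of $g$ is then
\begin{equation}\label{centralizer}
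\langle h_1\rangle\times\cdots\times\langle h_m\rangle\times A(L),
\end{equation}
where $L$ is spanned by the vertices adjacent to the whole support of $g$. We call the groups $\langle h_i\rangle$ the \emph{factors} of $g$. The factors of an arbitrary element are defined by conjugation. They are canonical, and they do not change on passing to a nonzero power. For $l\in A(L)$, the factors of $h_1^{j_1}\cdots h_m^{j_m}l$ are those of $l$ together with the $\langle h_i\rangle$ for which $j_i\ne0$.

\subsection{The target groups}\label{Subsec-target}
Write $\Heis=\langle\alpha,\beta,z\mid[\alpha,\beta]=z,\ z\text{ central}\rangle$, and identify $\ZZ$ with $\langle z\rangle$. The letter $C$ stands for either $\ZZ$ or $\Heis$. To each we attach a group $K$, subgroups $P_k\le K$, and a homomorphism $\iota:C\to K$.
\begin{itemize}
\item If $C=\ZZ$, then $K$ is free on $x_1,x_2,x_3$. For $k=1,2,3$, the subgroup $P_k$ is generated by the two letters other than $x_k$. We put $\iota(z)=x_1x_2^{-1}$.
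\item If $C=\Heis$, then $K=(\Heis*\langle u\rangle)\times(\Heis*\langle u\rangle)$. For $k=1,2$, the subgroup $P_k$ consists of the pairs whose $k$-th entry lies in $\Heis$. We put $\iota(g)=(g,g)$.
\end{itemize}
Let $P_{ik}\le K^n$ consist of the tuples whose $i$-th entry lies in $P_k$, and form the multiple HNN extension
$$\GG_n(C)=\langle\,K^n,\ t_{ik}\mid t_{ik}\text{ commutes with }P_{ik}\,\rangle.$$
Comparing presentations, we see that $\uA=\GG_3(\ZZ)$ and $\uB=\GG_2(\Heis)$.

\section{Colorings of graph manifolds}\label{Sec-Color}

\begin{definition}\label{coloring}
A \emph{$C$-coloring with $n$ colors} of a standard manifold $M$ consists of a color $i(v)\in\{1,\dots,n\}$ for each vertex $v$, and homomorphisms $\xi^1,\dots,\xi^n:\pi_1(M)\to C$, such that:
\begin{enumerate}
\item the two endpoints of every edge have different colors;
\item each $\xi^j$ maps the JSJ torus groups into $\langle z\rangle$, and $\xi^j(f_v)=1$ if and only if $j=i(v)$;
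\item at each vertex $v$, the \emph{exponents} $m_\delta$, defined by $\xi^{i(v)}(c_\delta)=z^{m_\delta}$ for $\delta\in\Ends(v)$, can be grouped into pairs with sum zero.
\end{enumerate}
\end{definition}

The exponents are nonzero, because $z^{b_\delta m_\delta}=\xi^{i(v)}(f_{\bar\delta})\ne1$. This section is devoted to the following statement.

\begin{prop}\label{colorings}
Every standard manifold has a finite cover that admits an $\Heis$-coloring with two colors. Every nonpositively curved standard manifold has a finite cover that admits a $\ZZ$-coloring with three colors.
\end{prop}

Throughout the section, $M$ is standard.

\subsection{Covers from stochastic matrices}

\begin{lemma}\label{cover}
Let $\Omega$ be a finite set. For each edge $e$ of $\Lambda$, let $W_e$ be a symmetric $\Omega\times\Omega$ matrix with nonnegative rational entries and row sums $1$. Let $d$ be a common denominator of all the entries. Then $M$ has a possibly disconnected finite cover with pieces $J_{v,x}$ over $J_v$, indexed by $x\in\Omega$, with the following property. For $\delta\in\Ends(v)$, the piece $J_{v,x}$ has $d$ boundary tori over $T_\delta$, each with the same numbers $p_\delta,b_\delta$, and exactly $d\,W_{e(\delta)}(x,y)$ of them are glued to $J_{v(\bar\delta),y}$.
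\end{lemma}

\begin{proof}
Since $F_v$ has positive genus, it has a connected cyclic cover $F'_v$ of degree $d$ that is trivial over the boundary. Let each $J_{v,x}$ be a copy of $F'_v\times S^1$. Give the label $y$ to $d\,W_{e(\delta)}(x,y)$ of its $d$ tori over $T_\delta$. By symmetry, equally many tori of $J_{v(\bar\delta),y}$ over $T_{\bar\delta}$ have the label $x$. Match these two sets, and glue by the gluing map of $M$.
\end{proof}

The charge of $J_{v,x}$ is $dk_v$. When the cover is disconnected, we keep one component.

\begin{lemma}\label{extension}
For each vertex $v$, let $n_v$ be an integer divisible by all the $b_\delta$. Put
$$m_\delta=(n_{v(\bar\delta)}-p_\delta n_{v(\delta)})/b_\delta.$$
Then there is a homomorphism $\xi:\pi_1(M)\to\Heis$ with $\xi(f_v)=z^{n_v}$ and $\xi(c_\delta)=z^{m_\delta}$. If $\sum_{\delta\in\Ends(v)}m_\delta=0$ for all $v$, then $\xi$ can be chosen with values in $\langle z\rangle$.
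\end{lemma}

\begin{proof}
The group $\pi_1(F_v)$ has the single relator $\prod_j[\alpha_j,\beta_j]\prod_\delta c_\delta$. Define $\xi$ on $f_v$ and the $c_\delta$ as required, and let $m=\sum_{\delta\in\Ends(v)}m_\delta$. If $m=0$, kill all the $\alpha_j,\beta_j$. Otherwise, send $\alpha_1$ to $\alpha$ and $\beta_1$ to $\beta^{-m}$, and kill the others. This defines a homomorphism on $\pi_1(J_v)$. The two restrictions to a JSJ torus take values in $\langle z\rangle$ and agree on both fibers. The fibers generate a subgroup of finite index, so the restrictions are equal and we can glue.
\end{proof}

\subsection{Two colors}

\begin{lemma}\label{two}
Some finite cover of $M$ admits an $\Heis$-coloring with two colors.
\end{lemma}

\begin{proof}
Let $\Omega=\{(\pm1,0),(0,\pm1)\}$. Put $W_e(x,y)=1/2$ if $x$ and $y$ are perpendicular, and $W_e(x,y)=0$ otherwise. In the cover given by Lemma \ref{cover}, color $J_{v,x}$ by the index of the zero coordinate of $x$. Let $N>0$ be divisible by all the $b_\delta$, and obtain $\xi^j$ from Lemma \ref{extension} with $n_{v,x}=Nx_j$. Conditions (1) and (2) of Definition \ref{coloring} are immediate. Among the ends at $(v,x)$ over a given $\delta$, half have exponent $N/b_\delta$ and half have exponent $-N/b_\delta$. This gives (3).
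\end{proof}

\subsection{Rational solutions of the BKN equations}
By a \emph{solution of the BKN equations} we mean numbers $a_v>0$ and $\gamma_e\in(-1,1)$ such that
\begin{equation}\label{BKN}
\sum_{\delta\in\Ends(v)}\frac{\gamma_{e(\delta)}\,a_{v(\bar\delta)}}{b_\delta}=k_va_v\quad\text{for every vertex }v.
\end{equation}
These are the equations of Buyalo, Kobel'ski\u{\i} and Neumann. It is well known that nonpositive curvature gives a real solution \cite{BS}. We recall the reason, and then make the solution rational.

\begin{lemma}\label{rational}
If $M$ is nonpositively curved, then the BKN equations of some finite cover have a rational solution.
\end{lemma}

\begin{proof}
Apply Lemma \ref{cover} with $|\Omega|=5$ and all matrix entries equal to $1/5$. The cover is connected. So we may assume that either all charges vanish, or at least five do not.

The group $\pi_1(M)$ acts properly and cocompactly on a CAT(0) space. By the Flat Torus Theorem, translation length defines an inner product on each $H_1(T_\delta;\RR)$. Let $a_v$ be the translation length of $f_v$, and let $g_{e(\delta)}=\langle f_\delta,f_{\bar\delta}\rangle$. The minimal set of $f_v$ splits as $Y\times\RR$, and $\pi_1(J_v)$ acts on the second factor by translations (see \cite[II.6.8 and II.7.1]{BH}). The resulting homomorphism to $\RR$ restricts to $\langle f_\delta,\cdot\,\rangle/a_v$ on $T_\delta$. Applying it to \eqref{charge}, and using the independence of the two fibers on each torus, we obtain
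\begin{equation}\label{quadratic}
\sum_{\delta\in\Ends(v)}\frac{g_{e(\delta)}}{b_\delta}=k_va_v^2,\qquad |g_{e(\delta)}|<a_{v(\delta)}a_{v(\bar\delta)}.
\end{equation}

Write the left side of the equation as $(Dg)_v$, where $D$ is a rational linear map. A vector $(s_v)$ is orthogonal to the image of $D$ exactly when $s_{v(\delta)}+s_{v(\bar\delta)}=0$ for all $\delta$. Hence $(k_va_v^2)$ lies in the image if and only if $q(a)=0$, where the form $q$ is defined as follows. If $\Lambda$ is not bipartite, then $q=0$. Otherwise $q(a)=\sum_v s_vk_va_v^2$, where the signs $s_v=\pm1$ describe the bipartition.

If $q\ne0$, then it has rank at least five. It is indefinite, since it vanishes at a vector with positive coordinates. By Meyer's theorem \cite[IV.3.2]{Serre}, its nondegenerate part has a nontrivial rational zero. Projection from that zero shows that the rational zeros of $q$ are dense in the real ones.

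In every case we can therefore move $a$ slightly to a rational zero of $q$. We can then move $g$ slightly to a rational vector so that \eqref{quadratic} holds again. Put $\gamma_{e(\delta)}=g_{e(\delta)}/(a_{v(\delta)}a_{v(\bar\delta)})$.
\end{proof}

\subsection{Three colors}
The weights $(1\pm\gamma)/2$ realize $\gamma$ as an average of signs. Svetlov used them to construct a virtual fiber (\cite{Sv}, see also \cite[Subsection 3.4]{Liu}). We need a version for vectors in which the position of a zero coordinate changes at every step.

\begin{lemma}\label{matrix}
Let $\epsilon\in(0,1/2)$ and $\gamma$ be rational, and put $\mu=(1-\epsilon^2)/(1-2\epsilon)$. Suppose that $\mu|\gamma|\le1$. Let $\Omega\subset\QQ^3$ consist of the $24$ signed permutations of $(1,\epsilon,0)$. Then there is a symmetric $\Omega\times\Omega$ matrix $W$, with nonnegative rational entries and row sums $1$, such that
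$$\sum_{y\in\Omega}W(x,y)\,y=\gamma x\quad\text{for all }x\in\Omega.$$
Moreover, if $x_i=0$, then $W(x,y)$ vanishes when $y_i=0$, and it does not depend on the sign of $y_i$.
\end{lemma}

\begin{proof}
Put $W(x,y)=0$ if $x$ and $y$ have their zero in the same position. Otherwise there is exactly one index $r$ with $x_ry_r\ne0$. Let $\sigma$ be the sign of $x_ry_r$, and put
$$W(x,y)=\begin{cases}
(1-2\epsilon)(1+\sigma\mu\gamma)/4&\text{if }|x_r|=|y_r|=1,\\
\epsilon(1+\sigma\gamma)/4&\text{if }|x_r|\ne|y_r|,\\
0&\text{if }|x_r|=|y_r|=\epsilon.
\end{cases}$$
This matrix is symmetric and satisfies the last assertion. It is nonnegative because $|\gamma|\le\mu|\gamma|\le1$. It is invariant under signed permutations, so it suffices to check the row of $x=(1,\epsilon,0)$. Three groups of four vectors contribute:
$$\begin{array}{c|c|c}
y&\sum W(x,y)&\sum W(x,y)\,y\\ \hline
(\pm1,0,\pm\epsilon)&1-2\epsilon&((1-\epsilon^2)\gamma,0,0)\\
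(\pm\epsilon,0,\pm1)&\epsilon&(\epsilon^2\gamma,0,0)\\
(0,\pm1,\pm\epsilon)&\epsilon&(0,\epsilon\gamma,0)
\end{array}$$
The totals are $1$ and $\gamma x$.
\end{proof}

\begin{lemma}\label{three}
If the BKN equations of $M$ have a rational solution, then some finite cover of $M$ admits a $\ZZ$-coloring with three colors.
\end{lemma}

\begin{proof}
Since every $|\gamma_e|$ is less than $1$, we can choose $\epsilon$ so small that $\mu|\gamma_e|\le1$ for all $e$. Let $W_e$ be the matrix of Lemma \ref{matrix} for $\gamma_e$, and form the cover of Lemma \ref{cover}. Color $J_{v,x}$ by the index of the zero coordinate of $x$. Adjacent pieces then have different colors.

For $j=1,2,3$, put $n_{v,x}=Na_vx_j$, where the integer $N>0$ is so divisible that Lemma \ref{extension} applies. The numbers $m_\delta$ of that lemma, summed over the ends at $(v,x)$, give
$$Nd\sum_{\delta\in\Ends(v)}\sum_{y\in\Omega}W_{e(\delta)}(x,y)\,\frac{a_{v(\bar\delta)}y_j-p_\delta a_vx_j}{b_\delta}.$$
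By Lemma \ref{matrix} and \eqref{BKN}, this equals
$$Ndx_j\Bigl(\sum_{\delta\in\Ends(v)}\frac{\gamma_{e(\delta)}a_{v(\bar\delta)}}{b_\delta}-k_va_v\Bigr)=0.$$
So we obtain homomorphisms $\xi^j$ with values in $\langle z\rangle$, and they satisfy Definition \ref{coloring}(2). If $x_i=0$, then an end over $\delta$ leading from $(v,x)$ to $(v(\bar\delta),y)$ has exponent $Na_{v(\bar\delta)}y_i/b_\delta$. Changing the sign of $y_i$ pairs off these exponents.
\end{proof}

Lemmas \ref{two}, \ref{rational} and \ref{three} prove Proposition \ref{colorings}.

\section{Virtual embedding}\label{Sec-Embed}

In this section we convert a coloring into an embedding. The notation is that of Subsection \ref{Subsec-target}.

\begin{prop}\label{embedding}
If a standard manifold $M$ admits a $C$-coloring with $n$ colors, then $\pi_1(M)$ virtually embeds into $\GG_n(C)$.
\end{prop}

\subsection{Labelled trees}
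A \emph{flag} of a tree is a vertex together with an incident edge. The next lemma is a form of the familiar embedding of an amalgam into an HNN extension whose stable letter centralizes the associated subgroup.

\begin{lemma}\label{criterion}
Let $G$ act faithfully and without inversions on a tree. Let $\varphi:G\to Q$ be a homomorphism, and let $R_1,\dots,R_s$ be subgroups of $Q$. Suppose that there is a $\varphi$-equivariant map $\lambda$ from the set of flags to $\bigsqcup_jQ/R_j$ which is injective on the flags at each vertex. Then $G$ embeds into
$$\langle\,Q,\ t_1,\dots,t_s\mid t_j\text{ commutes with }R_j\,\rangle.$$
\end{lemma}

\begin{proof}
For a flag $\eta$ with $\lambda(\eta)=qR_j$, the element $\tau(\eta)=qt_jq^{-1}$ is well defined. Orient the edges $G$-invariantly. To an edge with initial flag $\eta$ and terminal flag $\eta'$ assign $\tau(\eta)\tau(\eta')$, and to the reversed edge assign the inverse. For vertices $o,o'$, let $\omega(o,o')$ be the product of these elements along the geodesic from $o$ to $o'$. Then
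$$\omega(o,o')\,\omega(o',o'')=\omega(o,o''),\qquad \omega(go,go')=\varphi(g)\,\omega(o,o')\,\varphi(g)^{-1}.$$
It follows that $\Phi_o(g)=\omega(o,go)\varphi(g)$ is a homomorphism, and that $\Phi_{o'}$ is the conjugate of $\Phi_o$ by $\omega(o',o)$. In particular the kernel does not depend on $o$.

Given $g\ne1$, choose $o$ with $go\ne o$. Then $\omega(o,go)$ is a nonempty product of terms $qt_j^{\pm1}q^{-1}$. If two consecutive terms come from the same edge, their exponents are equal. Otherwise they come from distinct flags at one vertex, so they differ in the index $j$ or in the coset $qR_j$. Thus there is no subword $t_j^{\pm1}rt_j^{\mp1}$ with $r\in R_j$. By Britton's lemma $\omega(o,go)\notin Q$, and so $\Phi_o(g)\ne1$.
\end{proof}

\subsection{Planar surfaces}

\begin{lemma}\label{planar}
Let $S$ be a compact oriented planar surface with boundary curves $c_1,\dots,c_{r+2}$, where $r\ge1$. Let $m_1,\dots,m_r$ be nonzero integers, all equal to $\pm1$ if $C=\ZZ$. Then there is a homomorphism $\psi:\pi_1(S)\to K$ such that:
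\begin{enumerate}
\item $\psi(c_j)$ is conjugate to $\iota(z)^{m_j}$ for $j\le r$;
\item the set of boundary lines of the universal cover $\widetilde S$ admits a $\psi$-equivariant injection into $\bigsqcup_kK/P_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $C=\ZZ$. Draw $r$ disjoint bigons around a circle in the plane, and join them cyclically by $r$ edges to form a trivalent graph $Y$. Identify $S$ with a regular neighborhood of $Y$, so that $c_1,\dots,c_r$ lie inside the bigons. Label the outer side of each bigon by $x_1$, its inner side by $x_2$, and the joining edges by $x_3$. Direct the joining edges arbitrarily, and direct both sides of each bigon away from one of its two vertices. The two choices of that vertex make $c_j$ read a conjugate of $x_1x_2^{-1}$ and a conjugate of its inverse. So we can arrange that the homomorphism $\psi$ given by reading labels satisfies (1).

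The three edges at each vertex have distinct labels. Hence $\widetilde Y$ embeds $\psi$-equivariantly in the Cayley tree of $K$. The boundary curves of $S$ correspond to the cycles of $Y$ that omit one label. Therefore the boundary lines of $\widetilde S$ correspond to the pairs consisting of an index $k$ and a component of the subgraph of $\widetilde Y$ that omits $x_k$. Such a component lies in the subtree spanned by a unique left coset of $P_k$. The intersection of that subtree with $\widetilde Y$ is connected, so it equals the component. This proves (2).

Suppose that $C=\Heis$. Write $\pi_1(S)=\langle c_1,\dots,c_{r+2}\mid c_1\cdots c_{r+2}\rangle$, and put $m_{r+1}=m_{r+2}=1$. For $k=1,2$, define $\psi_k:\pi_1(S)\to\Heis*\langle u\rangle$ on the free basis $c_1,\dots,c_r,c_{r+k}$ by
$$\psi_k(c_j)=u^jz^{m_j}u^{-j}.$$
Then $\psi=(\psi_1,\psi_2)$ satisfies (1). The boundary lines correspond to the cosets $g\langle c_j\rangle$. Send such a coset to
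$$\psi_k(g)u^j\Heis\ \in\ (\Heis*\langle u\rangle)/\Heis=K/P_k,$$
where $k=1$ if $j\le r+1$, and $k=2$ if $j=r+2$. This map is well defined and equivariant. The exponent sum in $u$ recovers $j$. The groups $u^j\Heis u^{-j}$ generate their free product, so by normal forms $\psi_k(g)\in u^j\Heis u^{-j}$ only if $g\in\langle c_j\rangle$. Hence the map is injective.
\end{proof}

\subsection{Folding the pieces}
We now prove Proposition \ref{embedding}. In the first two steps, a color $i$ is fixed.

\medskip\noindent\textbf{Step 1. The cover $M^i$.}
If $C=\Heis$, let $M^i=M$. If $C=\ZZ$, we pass to a cyclic cover, as in \cite[Subsection 4.4]{Liu}. Let $l>0$ be a common multiple of the exponents at the vertices of color $i$. Let $M^i$ be the cover corresponding to $(\xi^i)^{-1}\langle z^l\rangle$, and on it replace $\xi^i$ by its $l$-th root. If $i(v)=i$, then $\xi^i(f_v)=1$, so each piece over $J_v$ is $F\times S^1$ for a finite cover $F$ of $F_v$. A boundary curve of $F$ over $c_\delta$ has degree $l/|m_\delta|$, so its new exponent is $\pm1$. These exponents sum to zero, because $\partial F$ is null-homologous.

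In both cases, each piece of color $i$ in $M^i$ has the form $F\times S^1$, where $F$ has genus $g\ge1$ and $\xi^i$ kills the fiber. The boundary curves of $F$ have nonzero exponents $m_1,-m_1,\dots,m_s,-m_s$, which are $\pm1$ if $C=\ZZ$.

\medskip\noindent\textbf{Step 2. The homomorphism $\varphi^i$.}
For such a piece, let $S$ be a planar surface with boundary curves $c_1,\dots,c_{s+g+1}$. Identify $F$ with the double of $S$ along the last $g+1$ curves. By the classification of surfaces, we can do so in such a way that the first copy of $S$ is oriented as $F$ is, and that for $j\le s$ the curve $c_j$ has exponent $m_j$ while its mirror image has exponent $-m_j$. The folding map $F\to S$ sends that mirror image, oriented as part of $\partial F$, to $c_j^{-1}$.

Apply Lemma \ref{planar} with $r=s+g-1\ge s$, and with $m_j=1$ for $s<j\le r$. On each boundary torus, the composition
$$\pi_1(F\times S^1)\longrightarrow\pi_1(F)\longrightarrow\pi_1(S)\stackrel{\psi}{\longrightarrow}K$$
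is conjugate to $\iota\circ\xi^i$. Use these compositions on the pieces of color $i$, and use $\iota\circ\xi^i$ on all other pieces. Gluing gives a homomorphism $\varphi^i:\pi_1(M^i)\to K$.

We call the tori $c_j\times S^1\subset M^i$ with $j>s$ the \emph{folding tori}. They cut each piece of color $i$ into two copies of $S\times S^1$.

\medskip\noindent\textbf{Step 3. The labelled tree.}
Let $G=\bigcap_i\pi_1(M^i)$, a finite-index subgroup of $\pi_1(M)$, and let
$$\varphi=(\varphi^1,\dots,\varphi^n):G\to K^n.$$
In the universal cover of $M$, take the planes over the JSJ tori and over the folding tori of all the $M^i$. They are disjoint, since the folding tori of $M^i$ lie inside pieces of color $i$. Let $\tree$ be the dual tree. The tori are two-sided, so $G$ acts on $\tree$ without inversions. The action is faithful, because the action on the JSJ tree is faithful.

The group $\pi_1(M^i)$ permutes the vertices of $\tree$ of color $i$, together with their flags. Such a vertex corresponds to a region $\widetilde S\times\RR$ with stabilizer $\pi_1(S)\times\ZZ$, and its flags correspond to the boundary lines of $\widetilde S$. The folding map is a homeomorphism on each half of $F$. So on this stabilizer, $\varphi^i$ is conjugate to the projection onto $\pi_1(S)$ followed by $\psi$. Translating the injection of Lemma \ref{planar}(2) by the conjugating element, we inject the flags at this vertex into
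$$\bigsqcup_kK/P_k=\bigsqcup_kK^n/P_{ik},$$
equivariantly for the stabilizer. Do this for one vertex in each $\pi_1(M^i)$-orbit, and extend $\varphi^i$-equivariantly.

Taking all colors together, we obtain a $\varphi$-equivariant map from the flags of $\tree$ to $\bigsqcup_{i,k}K^n/P_{ik}$ that is injective at each vertex. By Lemma \ref{criterion}, $G$ embeds into $\GG_n(C)$. Proposition \ref{embedding} is proved. \qed

\section{Special cube complexes of dimension three}\label{Sec-Three}

\begin{prop}\label{lower}
Let $M$ be a standard manifold all of whose charges are nonzero. Then no finite cover of $M$ is homotopy equivalent to a special cube complex of dimension at most three.
\end{prop}

By \eqref{charge}, each piece of $M$ has the following property:
\begin{itemize}
\item[$(*)$] a class in $H^1(J_v;\QQ)$ that vanishes on $f_{\bar\delta}$ for all $\delta\in\Ends(v)$ also vanishes on $f_v$.
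\end{itemize}
This property passes to finite covers, since the transfer of a class violating it would violate it downstairs.

We may therefore suppose, for a contradiction, that $M$ is standard, that its pieces satisfy $(*)$, and that $G=\pi_1(M)$ is the fundamental group of a special cube complex of dimension at most three. Then $G$ is a subgroup of some $A(\Gamma)$, and it preserves a convex subcomplex $X\subset\Sal(\Gamma)$ of dimension at most three that contains the identity vertex. As $G$ is finitely generated, we may assume that $\Gamma$ is finite, by intersecting $X$ with the subcomplex of a suitable finite subgraph.

Let $g\in G$ be nontrivial, with factors $\langle h_1\rangle,\dots,\langle h_m\rangle$. The combinatorial projection to $X$ is equivariant and does not increase distances, so $g$ attains its minimal displacement at a vertex of $X$. After conjugating so that this vertex is the identity, $g$ is cyclically reduced. The words $h_i^{\pm\infty}$ spell $m$ lines through the identity. Every vertex of their product $E(g)$ lies on a geodesic from $g^{-N}$ to $g^N$ for large $N$. Hence $E(g)\subset X$, and $m\le3$. The product of the factors acts cocompactly on $E(g)$.

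Let $\hyp(h_i)$ be the set of hyperplanes that cross a combinatorial axis of a nonzero power of $h_i$. It depends on neither the power nor the axis. The $m$-cubes of $E(g)$ correspond to the elements of $\hyp(h_1)\times\cdots\times\hyp(h_m)$.

In the rest of this section, $v,w$ and $e$ denote vertices and edges of the Bass--Serre tree, and $G_v,G_e$ are their stabilizers. Let $\Pi_v$ be the set of factors of the fiber $f_v\in G_v$. For an edge $e$ joining $v$ and $w$, let $\Pi_e=\Pi_v\cup\Pi_w$. This is the set of factors of $f_v^Nf_w$ for large $N$. Let $Z_e$ be the product of these factors, and put $E_e=E(f_v^Nf_w)$. Every element of $G_e$ has a nonzero power in $\langle f_v,f_w\rangle$, so its factors belong to $\Pi_e$. Thus $G_e\le Z_e$ preserves $E_e$, and we can choose the flats so that $E_{ge}=gE_e$ for all $g\in G$.

\begin{lemma}\label{counts}
We have $|\Pi_v|=2$ and $|\Pi_e|=3$ for all $v$ and $e$.
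\end{lemma}

\begin{proof}
Conjugate so that $f_v$ is cyclically reduced. Then $G_v$ lies in the centralizer \eqref{centralizer} of $f_v$. The kernel of the projection $G_v\to A(L)$ is central in $G_v$, so it equals $\langle f_v\rangle$. For a neighbor $w$, the fiber $f_w$ therefore has nontrivial projection, and $\Pi_w\not\subset\Pi_v$. By symmetry $\Pi_v\not\subset\Pi_w$.

If $\Pi_v=\{\langle h\rangle\}$, it follows that the projection $G_v\to\langle h\rangle$ kills the fibers of all neighbors. It does not kill $f_v$, which contradicts $(*)$. So $2\le|\Pi_v|<|\Pi_e|\le3$.
\end{proof}

\begin{lemma}\label{continue}
If a $3$-cube lies in $E_e$, and $v$ is an endpoint of $e$, then the cube lies in $E_{e'}$ for some other edge $e'$ at $v$.
\end{lemma}

\begin{proof}
Conjugate so that the identity lies in $X$ and $f_v$ is cyclically reduced, with support $U$ and factors $\langle h_1\rangle,\langle h_2\rangle$. Let $L$ be as in \eqref{centralizer}. The intersection of $X$ with $\Sal(U)\times\Sal(L)$ is a convex $G_v$-invariant subcomplex, so it is a product $Y'\times Y$. Since $Y'$ contains the plane $E(f_v)$, the complex $Y$ is a tree. The surface group $\pi=G_v/\langle f_v\rangle$ embeds into $A(L)$, so it acts freely on $Y$.

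For an edge $e'$ at $v$, let $\langle h_{e'}\rangle$ be the third member of $\Pi_{e'}$. The peripheral subgroup $G_{e'}/\langle f_v\rangle$ of $\pi$ acts on $Y$ as a nontrivial subgroup of $\langle h_{e'}\rangle$. Its axis $\ell_{e'}\subset Y$ therefore crosses exactly the hyperplanes in $\hyp(h_{e'})$.

The boundary curves of the surface sum to zero in homology. So the closed geodesics that represent them in the graph $Y/\pi$ traverse each edge an even number of times in total. As the action is free, this says that each edge of $Y$ lies on $\ell_{e'}$ for an even number of edges $e'$ at $v$.

The given cube is dual to a triple of hyperplanes in $\hyp(h_1)\times\hyp(h_2)\times\hyp(h_e)$. By the parity statement, the third of them belongs to $\hyp(h_{e'})$ for some $e'\ne e$ at $v$. So $E_{e'}$ contains a cube dual to the same triple. The intersection of the three hyperplanes in $X$ is convex and has dimension zero. It is thus a point, and the two cubes coincide.
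\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Fix a $3$-cube $\sigma$ in one of the flats. By Lemma \ref{continue}, it lies in the flats of infinitely many edges. Infinitely many of these belong to one orbit, say $g_1e,g_2e,\dots$. The cubes $g_j^{-1}\sigma$ lie in $E_e$, so two of them, with indices $j\ne k$, are in the same $Z_e$-orbit. Since $A(\Gamma)$ acts freely on cubes, $g_j^{-1}g_k\in Z_e$. This element of $G$ centralizes $G_e$, and hence lies in $G_e$. So $g_je=g_ke$, a contradiction.
\end{proof}

\section{Integral representations of graph products}\label{Sec-Integral}

Finite graph products of subgroups of Coxeter groups are linear by work of Hsu and Wise \cite{HsW}. Berlai and de la Nuez Gonz\'alez showed that finite graph products preserve linearity over the complex numbers \cite{BN}, and Danciger, Gu\'eritaud and Kassel showed that free products preserve linearity over $\ZZ$ \cite{DGK}. The construction below is modelled on the Tits representation of a Coxeter group, with quadratic forms in place of real coordinates.

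\begin{prop}\label{integral}
Let $G$ be the graph product of finitely many groups $G_s\le\GL(d_s,\ZZ)$. Then $G$ is linear over $\ZZ$. If all the $G_s$ are upper unitriangular, then $G$ is residually torsion-free nilpotent, and it embeds into $\SL(N,\ZZ)$ for $N=\sum_sd_s(d_s+1)/2$.
\end{prop}

\begin{proof}
We may assume that no $G_s$ contains an orthogonal matrix other than $I$. This is automatic in the unitriangular case. In general it is achieved by the embedding
$$g\longmapsto\begin{pmatrix}g&g-I\\0&I\end{pmatrix}.$$
Let $d=\max_sd_s$ and $\kappa=4d(d+1)$. Consider the lattice of tuples $(Y_s)$, where $Y_s$ is a symmetric integral matrix of size $d_s$. For $g\in G_s$, define the \emph{gain} to be $\Delta=\tr(gY_sg^T)-\tr(Y_s)$, and let $g$ act linearly by
$$Y_t\longmapsto\begin{cases}gY_sg^T&\text{if }t=s,\\ Y_t&\text{if $t$ is adjacent to $s$},\\ Y_t+\kappa\Delta I&\text{otherwise}.\end{cases}$$
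Gains add under composition, so this is an action of $G_s$. If $s$ and $t$ are adjacent, then $G_s$ does not change $Y_t$ and $G_t$ does not change $Y_s$, so the two actions commute. We obtain a representation of $G$, and we claim that it is faithful.

Call a symmetric matrix $Y$ \emph{round} if $\rho I\le Y\le(1+\frac1{2d})\rho I$ as quadratic forms, for some $\rho>0$. A nontrivial $g\in G_s$ is integral, invertible and not orthogonal, so $\tr(gg^T)\ge d_s+1$. If $Y_s$ is round, then $\tr(gY_sg^T)\ge\rho(d_s+1)$, while $\tr(Y_s)\le\rho(d_s+\frac12)$. Hence $\Delta\ge\tr(gY_sg^T)/(2d+2)$, and
\begin{equation}\label{gain}
\kappa\Delta\ \ge\ 2d\,\tr(gY_sg^T)\ >\ 2d\,\tr(Y_s)\ >\ 0.
\end{equation}

Write a nontrivial element of $G$ as a shortest product $g_\ell\cdots g_1$ with $g_j\in G_{s_j}$. Then no $g_j$ is trivial, and between two occurrences of a vertex $s$ there occurs a vertex that is neither equal nor adjacent to $s$. Apply $g_1,g_2,\dots$ in turn to $(I,\dots,I)$. We show by induction on $j$ that the coordinate $Y_{s_j}$ is round just before step $j$.

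By the induction hypothesis and \eqref{gain}, all earlier gains are positive. So all coordinates are positive definite, and each earlier step has added a nonnegative multiple of $I$ to every coordinate other than its own. Let $s=s_j$. If $s$ has not occurred before, then $Y_s$ is a positive multiple of $I$, which is round.

Otherwise, let $j'<j$ be the last occurrence of $s$, and let $Y'$ be the value of $Y_s$ just after step $j'$. Let $j''$ be the first index between $j'$ and $j$ such that $t=s_{j''}$ is not adjacent to $s$. By \eqref{gain}, step $j'$ adds at least $\tr(Y')I$ to $Y_t$. The vertex $t$ does not occur between $j'$ and $j''$, so $\tr(Y_t)\ge\tr(Y')$ just before step $j''$. By \eqref{gain} again, that step adds at least $2d\,\tr(Y')I$ to $Y_s$. Just before step $j$ we therefore have $Y_s=Y'+\rho I$, where
$$0\le Y'\le\tr(Y')I\le\frac{\rho}{2d}I.$$
So $Y_s$ is round, and the induction is complete. Every step thus increases $\sum_s\tr(Y_s)$ strictly, and the representation is faithful.

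Now suppose that the $G_s$ are upper unitriangular. Each of them acts unipotently, so the image lies in $\SL(N,\ZZ)$. Regard $\kappa$ as an indeterminate. The same formulas define a representation over $\ZZ[\kappa]$, which is faithful because it has a faithful specialization. Modulo $\kappa$, it is upper unitriangular in a suitably ordered basis. Its image thus lies in $I+\mathfrak n$, where $\mathfrak n$ is the ring of matrices that are strictly upper triangular modulo $\kappa$. The image $\mathfrak n_j$ of $\mathfrak n$ modulo $\kappa^j$ is a nilpotent ring without additive torsion. So $I+\mathfrak n_j$ is a torsion-free nilpotent group, and each nontrivial element of $G$ survives in it for large $j$.
\end{proof}

\section{Proof of the main theorems}\label{Sec-Proof}

We first deal with the manifolds that have no standard cover.

\begin{lemma}\label{Seifert}
Let $M$ be an aspherical compact Seifert fibered space. Then $\pi_1(M)$ virtually embeds into $\uB$. If $M$ is nonpositively curved, then $\pi_1(M)$ also virtually embeds into $\uA$.
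\end{lemma}

\begin{proof}
Let $\Sigma_g$ be the closed orientable surface of genus $g$. Regard $\Sigma_2$ as the double of a pair of pants, and compose the folding map with the homomorphism of Lemma \ref{planar}. As in Step 3 of Section \ref{Sec-Embed}, Lemma \ref{criterion} applies to the tree dual to the three folding curves. It embeds $\pi_1(\Sigma_2)$ into $\GG_1(C)$. For $n\ge2$, the graph product $\GG_n(C)$ contains $\GG_1(C)\times K$ as the subgroup of a full subgraph. Hence it contains $\pi\times K$ whenever $\pi$ is a finitely generated free group, or $\pi=\pi_1(\Sigma_g)$ with $g\ge2$.

If $M$ has boundary or is nonpositively curved, then it is virtually the product of a surface and a circle (see \cite[Subsection 2.1]{Liu}). Since $\uA$ and $\uB$ also contain $\ZZ^3$, both assertions hold in this case. Otherwise, $M$ is virtually a circle bundle over some $\Sigma_g$ with $g\ge1$, whose group is
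$$\langle\,\alpha_j,\beta_j,f\mid f\text{ central},\ \textstyle\prod_j[\alpha_j,\beta_j]=f^e\,\rangle.$$
Send $f,\alpha_1,\beta_1$ to $z,\alpha,\beta^e$, and kill the other generators. Together with the bundle projection, this embeds the group into $\pi_1(\Sigma_g)\times\Heis$. For $g\ge2$, we have seen that the latter lies in $\uB$. For $g=1$, it lies in $\Heis\times\Heis\le\uB$.
\end{proof}

\begin{lemma}\label{Sol}
The fundamental group of a $\Sol$-manifold is not virtually residually torsion-free nilpotent. It has a bi-orderable finite-index subgroup that embeds into $\SL(3,\ZZ)$.
\end{lemma}

\begin{proof}
Every finite-index subgroup contains a finite-index subgroup $\ZZ^2\rtimes_U\ZZ$, where $U\in\SL(2,\ZZ)$ has positive irrational eigenvalues. The $(j+1)$-st term of its lower central series contains $(U-I)^j\ZZ^2$, which has finite index in $\ZZ^2$. So $\ZZ^2$ dies in every torsion-free nilpotent quotient. The affine action embeds $\ZZ^2\rtimes_U\ZZ$ into $\SL(3,\ZZ)$. An eigenfunctional of $U$ gives a $U$-invariant order on $\ZZ^2$, which extends lexicographically to a bi-order.
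\end{proof}

If a graph manifold has boundary and is not Seifert fibered, then its double is a closed nonpositively curved graph manifold, by a theorem of Leeb (\cite{Le}, see \cite[Lemma 5.3]{Liu}). In particular the double is not a $\Sol$-manifold. It retracts onto the original manifold. In view of Lemma \ref{Seifert} and Subsection \ref{Subsec-GM}, it therefore suffices to construct the embeddings for standard manifolds.

\begin{proof}[Proof of Theorem \ref{main-A}]
For (1) $\Rightarrow$ (3), recall that $\Sol$-manifolds are not nonpositively curved. So we may assume that $M$ is standard. Propositions \ref{colorings} and \ref{embedding} virtually embed $\pi_1(M)$ into $\GG_3(\ZZ)=\uA$.

For (3) $\Rightarrow$ (2), take the corresponding cover of the Salvetti complex of $\uA$. It is special and aspherical. A set of pairwise commuting generators of $\uA$ contains at most one of the letters $t_{ik}$, and at most one letter $x_{ik}$ for each $i$. So the dimension is at most four.

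The implication (2) $\Rightarrow$ (1) is part of \cite[Theorem 1.1]{Liu}, which asserts it for special cube complexes of any dimension.

For the last statement, take two copies of $F\times S^1$, where $F$ has genus one and two boundary curves, and join them along two tori. On the first torus, glue by $f_{\bar\delta}=c_\delta$ and $c_{\bar\delta}=f_\delta$. On the second, glue by $f_{\bar\delta}=f_\delta+c_\delta$ and $c_{\bar\delta}=-c_\delta$. The result is a standard manifold in which every $b_\delta$ and both charges equal $1$. The numbers $a_v=1$ and $\gamma_e=1/2$ solve \eqref{BKN}. By Lemma \ref{three} and Proposition \ref{embedding}, this manifold satisfies (3), and hence (1). By Proposition \ref{lower}, it is not virtually homotopy equivalent to a special cube complex of dimension at most three.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-B}]
For (1) $\Rightarrow$ (2), we may assume that $M$ is standard. Propositions \ref{colorings} and \ref{embedding} virtually embed $\pi_1(M)$ into $\GG_2(\Heis)=\uB$. The vertex groups of $\uB$ are unitriangular groups of sizes three and two, so (2) $\Rightarrow$ (3) follows from Proposition \ref{integral}. Lemma \ref{Sol} gives (3) $\Rightarrow$ (1).
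\end{proof}

\begin{proof}[Proof of Corollary \ref{main-cor}]
Proposition \ref{integral} embeds $\uB$ into $\SL(N,\ZZ)$ with $N=4\cdot6+8\cdot3=48$. A graph manifold that is not aspherical has finite fundamental group. So the first statement follows from Theorem \ref{main-B} and Lemma \ref{Sol}.

A compact manifold with boundary is a retract of its double, and linearity over $\ZZ$ passes to finite-index overgroups by induced representations. For the second statement we may thus assume that the manifold is closed and orientable. By the prime decomposition and geometrization, its group is a free product $G_1*\cdots*G_m$, where each $G_j$ is finite, infinite cyclic, or the group of a closed hyperbolic, mixed, or aspherical graph manifold. In the hyperbolic and mixed cases, $G_j$ virtually embeds into a finitely generated right-angled Artin group \cite{Ag,PW2}.

Residually torsion-free nilpotent groups are bi-orderable. So by Theorem \ref{main-B}, Proposition \ref{integral} and Lemma \ref{Sol}, every $G_j$ has a finite-index normal subgroup $G'_j$ that is bi-orderable and linear over $\ZZ$. Then $G_j$ is linear over $\ZZ$, and so is the free product, by Proposition \ref{integral}. Note that $\GL(n,\ZZ)$ embeds into $\SL(n+1,\ZZ)$.

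Finally, consider the kernel of the map from the free product to $\prod_jG_j/G'_j$. It has finite index. By the Kurosh theorem, it is a free product of a free group and conjugates of the $G_j'$. Free products of bi-orderable groups are bi-orderable \cite{Vi}, so this kernel is bi-orderable.
\end{proof}

\begin{remark}
A uniform dimension over $\ZZ$ is possible only up to finite index. Suppose that the torus knot group $\langle x,y\mid x^2=y^p\rangle$, with $p$ an odd prime, embeds into $\GL(n,\QQ)$. Conjugation by $y$ is then a linear map of order $p$ on the rational span of the image, so $n^2\ge p-1$.
\end{remark}

\begin{thebibliography}{BRW}

\bibitem[Ag]{Ag} I.~Agol, \textit{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc.~Math. \textbf{18} (2013), 1045--1087.

\bibitem[BN]{BN} F.~Berlai, J.~de la Nuez Gonz\'alez, \textit{Linearity of graph products}, \texttt{arXiv:1906.11958}.

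\bibitem[BRW]{BRW} S.~Boyer, D.~Rolfsen, B.~Wiest, \textit{Orderable $3$-manifold groups}, Ann.~Inst.~Fourier \textbf{55} (2005), 243--288.

\bibitem[BH]{BH} M.~R.~Bridson, A.~Haefliger, \textit{Metric Spaces of Non-Positive Curvature}, Grundlehren Math.~Wiss. 319, Springer, 1999.

\bibitem[BS]{BS} S.~V.~Buyalo, P.~V.~Svetlov, \textit{Topological and geometric properties of graph manifolds}, Algebra i Analiz \textbf{16} (2004), no.~2, 3--68.

\bibitem[DGK]{DGK} J.~Danciger, F.~Gu\'eritaud, F.~Kassel, \textit{Combination theorems in convex projective geometry}, preprint, 2024.

\bibitem[HP]{HP} M.~F.~Hagen, P.~Przytycki, \textit{Cocompactly cubulated graph manifolds}, Israel J.~Math. \textbf{207} (2015), 377--394.

\bibitem[HW]{HW} F.~Haglund, D.~T.~Wise, \textit{Special cube complexes}, Geom.~Funct.~Anal. \textbf{17} (2008), 1551--1620.

\bibitem[HsW]{HsW} T.~Hsu, D.~T.~Wise, \textit{On linear and residual properties of graph products}, Michigan Math.~J. \textbf{46} (1999), 251--259.

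\bibitem[KL]{KL} M.~Kapovich, B.~Leeb, \textit{$3$-manifold groups and nonpositive curvature}, Geom.~Funct.~Anal. \textbf{8} (1998), 841--852.

\bibitem[Le]{Le} B.~Leeb, \textit{$3$-manifolds with(out) metrics of nonpositive curvature}, Invent.~Math. \textbf{122} (1995), 277--289.

\bibitem[Liu]{Liu} Y.~Liu, \textit{Virtual cubulation of nonpositively curved graph manifolds}, J.~Topol. \textbf{6} (2013), 793--822, \texttt{arXiv:1110.1940}.

\bibitem[PW1]{PW1} P.~Przytycki, D.~T.~Wise, \textit{Graph manifolds with boundary are virtually special}, J.~Topol. \textbf{7} (2014), 419--435.

\bibitem[PW2]{PW2} P.~Przytycki, D.~T.~Wise, \textit{Mixed $3$-manifolds are virtually special}, J.~Amer.~Math.~Soc. \textbf{31} (2018), 319--347.

\bibitem[Se]{Serre} J.-P.~Serre, \textit{A Course in Arithmetic}, Grad.~Texts in Math. 7, Springer, 1973.

\bibitem[Ser]{Serv} H.~Servatius, \textit{Automorphisms of graph groups}, J.~Algebra \textbf{126} (1989), 34--60.

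\bibitem[Sv]{Sv} P.~V.~Svetlov, \textit{Graph-manifolds of nonpositive curvature are virtually fibered over a circle}, St.~Petersburg Math.~J. \textbf{14} (2003), 847--856.

\bibitem[Vi]{Vi} A.~A.~Vinogradov, \textit{On the free product of ordered groups}, Mat.~Sbornik \textbf{25} (1949), 163--168.

\bibitem[Wi]{Wi} D.~T.~Wise, \textit{Linearity of graph-manifold groups}, preprint, 2026, \texttt{arXiv:2610.13801}.

\bibitem[WY]{WY} X.~Wu, S.~Ye, \textit{$3$-manifold groups are linear}, preprint, 2026, \texttt{arXiv:2610.17608}.

\end{thebibliography}

\end{document}
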